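\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Rb}{\overline{\mathbb R}}
\newcommand{\TP}{\mathbb TP}
\newcommand{\F}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Bal}{Bal}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\spn}{span}

\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
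\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{rem}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Tropical Grothendieck--Riemann--Roch}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Grothendieck--Riemann--Roch theorem, with values in tropical Chow groups, for arbitrary morphisms of compact tropical spaces. The spaces may be singular and of any dimension. Coherent sheaves are replaced by constructible functions satisfying a balancing condition, and away from the branch locus the direct image is Euler integration along the fibres. On a tropical manifold, the class of the constant function $1$ is the Todd polynomial of the Chern cycles. Shaw's tropical Noether formula is the case of a surface mapping to a point.

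As applications, we refine Noether's formula for a fibred surface to a linear equivalence on the base, and we show that compact tropical manifolds have exactly the same Chern numbers as stably almost complex manifolds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Noether's formula $\chi(\cO)=(K^2+c_2)/12$ for an algebraic surface is one of a series of Riemann--Roch theorems. Hirzebruch extended it to all dimensions. Grothendieck replaced the variety by a morphism, and the equality of numbers by an equality of cycle classes. Baum, Fulton and MacPherson \cite{BFM} allowed singularities. This paper is about the tropical counterpart of the last two steps.

Tropical manifolds are spaces built from Bergman fans of matroids. They carry Chern cycles \cite{Mik,Shaw,LRS}, and their topological Euler characteristic takes the place of $\chi(\cO)$ \cite{IKMZ}. Shaw conjectured that every compact tropical surface satisfies
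\begin{equation}\label{eq:noether}
\chi(X)=\frac{K_X^2+c_2(X)}{12},
\end{equation}
and proved this for the surfaces which arise from toric surfaces by sums and modifications \cite{Shaw}. L\'opez de Medrano, Rinc\'on and Shaw proved it for surfaces with a Delzant face structure, and conjectured that $\chi(X)=\deg\td(X)$ in every dimension \cite[Theorem 6.3, Conjecture 6.13]{LRS}. Cartwright has a version of \eqref{eq:noether} for tropical complexes \cite{Cart}, and Tsutsui studied the numbers $\deg (e^D\td(X))$ for divisors $D$ \cite{Tsu}.

For fans there is also a $K$-theory. Shah introduced Grothendieck weights, the $K$-theoretic analogues of Minkowski weights \cite{Shah}, and Wang developed them for matroids \cite{Wang}. Gross used Chern characters on toric varieties to define refined tropicalizations \cite{Gross}. Riemann--Roch formulas for matroids appear in \cite{BEST,LLPP,Cheng}, and Dupraz, Gross and Monin prove a ring-theoretic Grothendieck--Riemann--Roch theorem for Frobenius quotients \cite{DGM}. Our local definitions come from this circle of ideas. The global and relative theorems below are, to our knowledge, new.

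\bigskip
Here are the results, in the order in which they appear. All tropical spaces are compact, and their boundary has simple normal crossings, as in the definition of $c_2$ in \cite{Shaw}. They need not be smooth, projective or realizable, and their edge lengths may be arbitrary real numbers. Chow groups have rational coefficients. These conventions are set out in Section \ref{sec:prel}.

Section \ref{sec:bal} introduces the group $\Bal(X)$ of \emph{balanced functions}. Away from the boundary, these are the integer valued constructible functions which are locally Grothendieck weights. In other words, near each point they have the form $\lambda\mapsto\chi(V(\lambda),E)$, where $E$ is a $K$-class on a smooth projective toric variety and $\lambda$ runs over the cones of its fan. In Section \ref{sec:todd} we construct a Todd class homomorphism
$$\tau_X:\Bal(X)\to\CH_*(X),$$
whose image spans $\CH_*(X)$.

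A constructible function can be pushed forward along a morphism $f:X\to Y$ by
$$f_*\varphi(y)=\int_{f^{-1}(y)}\varphi\,d\chi .$$
This operation does not see the dilation factors of $f$. The locus in $Y$ over which such factors occur is the \emph{branch locus} of $f$ along $\varphi$, see Definition \ref{def:branch}. If it is empty we call $f$ \emph{unramified} along $\varphi$. The main theorem is proved in Section \ref{sec:grr}.

\begin{introthm}[Tropical Grothendieck--Riemann--Roch]\label{thm:grr}
Let $f:X\to Y$ be any morphism of tropical spaces and let $\varphi\in\Bal(X)$. There is a function $f_!\varphi\in\Bal(Y)$, equal to $f_*\varphi$ outside of the branch locus, such that
$$\tau_Y(f_!\varphi)=f_*\tau_X(\varphi)\quad\text{in }\CH_*(Y).$$
In particular, if $f$ is unramified along $\varphi$, then $f_*\varphi$ is balanced and $\tau_Y(f_*\varphi)=f_*\tau_X(\varphi)$.
\end{introthm}

On the branch locus, $f_!\varphi$ is constructed explicitly but depends on a choice of subdivision. Example \ref{ex:ram} shows that $f_*\varphi$ must be corrected there, and that no local rule gives an integer valued correction.

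Section \ref{sec:noether} returns to manifolds. Let $\F^p$ be the sheaf of tropical $p$-forms, so that $\F^0$ is the constant sheaf, and let $\rk\F^p$ be the function giving the ranks of its stalks.

\begin{introthm}\label{thm:todd}
On a tropical manifold $X$ the functions $\rk\F^p$ are balanced, and
$$\tau_X(\rk\F^p)=\ch(\Omega^p_X)\td(X),$$
where the right hand side is the usual polynomial in the Chern cycles of $X$. In particular, $\tau_X(\one_X)=\td(X)$.
\end{introthm}

\begin{introcor}\label{cor:sheaf}
Let $X$ be a tropical manifold and let $f:X\to Y$ be unramified along $\rk\F^p$. Then
$$f_*\big(\ch(\Omega_X^p)\td(X)\big)=\tau_Y\Big(\sum_q(-1)^q\rk R^qf_*\F^p\Big).$$
\end{introcor}

Maps to a point are always unramified. For $p=0$ this gives $\chi(X)=\deg\td(X)$, and hence \eqref{eq:noether}. Over a base of positive dimension one obtains more than a number, already for surfaces.

\begin{introcor}[Relative Noether formula]\label{cor:rel}
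Let $f:X\to Y$ be a non-constant morphism from a connected tropical surface to a connected tropical curve, unramified along $\one_X$. Then all but finitely many fibres have the same Euler characteristic $\chi_0$, and
$$f_*\,\frac{K_X^2+c_2(X)}{12}=-\frac{\chi_0}{2}K_Y+\sum_{y\in Y}\big(\chi(f^{-1}(y))-\chi_0\big)\,y\quad\text{in }\CH_0(Y).$$
\end{introcor}

Finally, \eqref{eq:noether} implies that $12$ divides $K_X^2+c_2(X)$. We determine all restrictions on Chern numbers, in all dimensions. Manifolds are allowed to be disconnected here.

\begin{introthm}\label{thm:cob}
Let $n\geq1$. A collection of numbers occurs as the Chern numbers of a compact tropical manifold of dimension $n$ if and only if it occurs as the Chern numbers of a closed stably almost complex manifold of real dimension $2n$.
\end{introthm}

\section{Preliminaries}\label{sec:prel}

\subsection{Tropical spaces}
Polyhedra are closed, and are defined by inequalities with integer linear parts and real constants. We change the usual sign and work with $\Rb=(-\infty,\infty]$.

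\begin{definition}
A \emph{tropical space} is a compact Hausdorff space with charts onto open subsets of sets $\Rb^r\times A$, where $A\subset\R^N$ is a finite union of polyhedra. A continuous map is a \emph{morphism} if locally each of its coordinates is either identically $\infty$ or the extension of an integer affine function. Changes of charts are required to be morphisms. The space is a \emph{tropical manifold} of dimension $n$ if each $A$ is the Bergman fan of a loopless matroid and has dimension $n-r$.
\end{definition}

Write $(u_1,\dots,u_r,z)$ for the coordinates of a chart. The number of infinite coordinates of a point is its sedentarity. The connected components of the loci of constant sedentarity are the \emph{strata}, and the closures of the strata of sedentarity $1$ are the \emph{boundary divisors}. We assume throughout that the boundary has simple normal crossings, meaning that the branches $\{u_i=\infty\}$ at any point lie on distinct boundary divisors. Thus the coordinates which are infinite at a point can be labelled $u_D$. A change of chart adds an affine function of $z$ to $u_D$. A morphism sends each stratum into a stratum.

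A \emph{box} is a compact subset $[c,\infty]^r\times A_0$ of a chart, where $A_0$ is a connected intersection of $A$ with a cube. A polyhedron of a stratum $S$ is a polyhedron in the intersection of $S$ with a box. A function is \emph{piecewise affine} if it is continuous, and affine with rational slopes on each of finitely many polyhedra covering its domain. By compactness, finite unions of polyhedra are preserved by intersections, and by images and preimages under morphisms.

A subset, function or cycle on $S$ is \emph{cylindrical} at a point $x\in\overline S$ if near $x$ it is invariant under translation of the coordinates which are finite on $S$ and infinite at $x$. It is cylindrical if this holds at all points. A piecewise affine function is \emph{of type $0$} if it is cylindrical. It is \emph{of type $D$} if it is cylindrical away from $D$ and its difference with $u_D$ is cylindrical along $D$.

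An \emph{embedding} of $S$ is an injective piecewise affine map $H:S\to\R^M$ such that $S$ is covered by finitely many polyhedra which $H$ maps isomorphically, as polyhedra with lattices, onto their images. A \emph{cell structure} is a finite polyhedral complex with support $H(S)$ whose cells are such images. Using a hyperplane arrangement, one finds a cell structure in which any finitely many given polyhedra are unions of cells. We identify $S$ with $H(S)$. However $H$ is not a morphism, and balancing and affine functions always refer to the charts of $S$.

\begin{lemma}\label{lem:embed}
Every stratum $S$ has an embedding whose coordinates are functions of type $0$, together with one function $h_D$ of type $D$ for each boundary divisor $D\not\supset S$.
\end{lemma}

\begin{proof}
Cover $\overline S$ by finitely many boxes. We claim that a function $h$ with integer slopes and of a given type, defined on the part of $S$ in some of the boxes, extends to such a function on $S$. It is enough to extend it to one more box $K$. After subtracting $u_D$ if necessary, $h$ and its domain are cylindrical in $K$. By compactness, for large $c$ they are pulled back along the truncation $u_i\mapsto\min(u_i,c)$. Write the truncated domain as a union of polytopes $P_i$ on which $h$ equals an integer affine function $\ell_i$. Let $d_i\geq0$ be a maximum of integer affine functions which vanishes exactly on $P_i$. For a large integer $k$, the function $\min_i(\ell_i+kd_i)$ agrees with $h$ on every $P_j$, and its pullback is the required extension. If the domain misses $K$, use the zero function.

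Starting from the empty domain gives $h_D$. Next extend all the coordinates of all the boxes, and subtract $h_D$ from those of type $D$. Lastly, for each pair of boxes $K,K'$, extend a function of type $0$ which vanishes on $K$ and is positive on $K'\setminus K$. For this one can take the pullback of $\min_i d_i$ on $K'$, or $1$ if the boxes are disjoint. Together these functions form an embedding.
\end{proof}

\subsection{Cycles and rational equivalence}
A cycle on a stratum is a finite balanced sum of polyhedra with rational weights. It may have components of several dimensions. A cycle on $X$ is a sum of cycles on its strata. We write $h\cdot Z$ for the corner locus of a piecewise affine function $h$ on a cycle $Z$, with the sign for which convex functions give effective divisors. These products are local, commute with each other, vanish when $h$ is affine, and satisfy the projection formula \cite{AR}.

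We use the rational equivalence of \cite{Mik,Shaw}, defined by families over $\TP^1$, in the following explicit form. Let $W=\sum w_P[P]$ be a cycle on a stratum $S\times\R$ of $X\times\TP^1$, and let $t$ be the last coordinate. If $\rho$ is the primitive generator of an extremal ray of the recession cone $\rec P$, then taking limits in the direction $\rho$ and projecting to $X$ gives an affine map $l_\rho$ from $P/\R\rho$ to a stratum of $X$. The difference of the fibres of $W$ over $\pm\infty$ is
$$\partial W=\sum_{P,\rho}w_P\,t(\rho)\,(l_\rho)_*[P/\R\rho].$$
Note that $l_\rho$ contracts every direction in the smallest face of $\rec P$ containing $\rho$. So a non-extremal ray would contribute zero, and $\partial W$ is unchanged by subdivision. Two cycles are rationally equivalent, written $\sim$, if they differ by a sum of terms $\partial W$. The quotient is $\CH_*(X)$.

For a morphism $f$ we have $f_*\partial W=\partial(f\times\mathrm{id})_*W$, polyhedron by polyhedron. If $f\times\mathrm{id}$ is injective on $P$, this is the multiplicativity of lattice indices. Otherwise it contracts a direction with $t=0$, and both sides vanish. Therefore $f_*$ is defined on Chow groups.

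Let $C=\sum w_P[P]$ be a cycle on $S$ and let $h$ be affine on each $P$. Applying $\partial$ to the graph of $h$ on $C$, completed to a cycle by vertical faces below $h\cdot C$, gives
\begin{equation}\label{eq:graph}
h\cdot C\ \sim\ \sum_{P,\rho}w_P\,h(\rho)\,(l_\rho)_*[P/\R\rho],
\end{equation}
where $h(\rho)$ is the slope of $h|_P$ along $\rho$. In particular $h\cdot C\sim0$ if $h$ is bounded.

\subsection{Constructible functions}
A function on a stratum $S$ is \emph{constructible} if it is a linear combination of indicator functions of polyhedra. Let $\chi_b$ be the bounded Euler characteristic, that is, the valuation which takes the value $1$ on all non-empty polyhedra. On the relative interior of a $k$-dimensional polyhedron containing no line, it is $(-1)^k$ if the polyhedron is bounded and $0$ otherwise.

For $\varphi$ constructible on $S$ and $x\in X$, put $\overline\varphi(x)=\int_{S\cap K}\varphi\,d\chi_b$, where $K$ is a sufficiently small box around $x$. This operation is additive and local, and it sends $\one_P$ to $\one_{\overline P}$. By induction on sedentarity, a function on $X$ which is constructible on each stratum can be written uniquely as
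\begin{equation}\label{eq:strata}
\varphi=\sum_S\overline{\varphi_S},\qquad\varphi_S\text{ constructible on }S.
\end{equation}
As in the introduction, $f_*\varphi$ is the integral over the compact fibres of $f$ with respect to the topological Euler characteristic.

\begin{lemma}\label{lem:push}
Suppose that $f:X\to Y$ maps the stratum $S$ to $S'$. For $\varphi$ constructible on $S$ and $y\in S'$, let $f^\circ_*\varphi(y)=\int_{S\cap f^{-1}(y)}\varphi\,d\chi_b$. Then $f_*\overline\varphi=\overline{f^\circ_*\varphi}$.
\end{lemma}

\begin{proof}
We may assume that $\varphi=\one_P$ and that $f$ is given by one affine map on $\overline P$. Then the right hand side is the indicator function of $\overline{f(P)}=f(\overline P)$, so we must show that the non-empty fibres of $f|_{\overline P}$ are acyclic. A fibre has a basis of neighbourhoods $O\subset\overline P$, the preimages of open boxes, for which $O\cap P$ is convex and non-empty. The same holds for each point of $\overline P$, so $O$ and $O\cap P$ have the same cohomology. Now pass to the limit over $O$.
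\end{proof}

\section{Balanced functions}\label{sec:bal}

\subsection{Todd series of simplicial fans}
Let $\Sigma$ be a rational simplicial fan, not necessarily complete. Identify rays with their primitive vectors and cones with their sets of rays. For a cone $\sigma$, let $N_\sigma$ be the lattice of its span and $M_\sigma$ the dual lattice. Let $\mult\sigma$ be the index in $N_\sigma$ of the group generated by its rays. Let $x_v$ be the function, linear on cones, which is $1$ on the ray $v$ and $0$ on the other rays, and put
$$x_\sigma=\mult\sigma\prod_{v\in\sigma}x_v .$$
Let $R(\Sigma)$ be the ring of piecewise power series on $\Sigma$. It is the quotient of $\Q[[x_v]]$ by the monomials whose support is not a cone.

A cycle $C$ is \emph{carried} by $\Sigma$ if it is given by weights $C(\sigma)$ on the cones. For a ray $v\notin\sigma$, the definition of the corner locus gives
\begin{equation}\label{eq:weight}
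(x_v\cdot C)(\sigma)=\frac{\mult\sigma}{\mult(\sigma\cup v)}\,C(\sigma\cup v),
\end{equation}
to be read as $0$ if $\sigma\cup v$ is not a cone. It follows that $R(\Sigma)$ acts on the cycles carried by $\Sigma$.

Let $h$ be linear on the cones of $\Sigma$, with rational slopes. For a cone $\nu$ define
$$\Td^h_\nu=x_\nu\sum_{m\in M_\nu,\ m\geq h\text{ on }\nu}e^{-m}
=\sum_{g}\prod_{v\in\nu}\frac{x_v\,(\zeta_{g,v}e^{-x_v})^{\lceil h(v)\rceil}}{1-\zeta_{g,v}e^{-x_v}} .$$
Here $g$ runs over $N_\nu/\sum\Z v$ and $\zeta_{g,v}=e^{2\pi i x_v(g)}$. The second expression shows that these are power series, compatible with restriction to faces. So they define an element $\Td^h_\Sigma\in R(\Sigma)$ with constant term $1$. For $h=0$ this is the equivariant Todd class $\Td_\Sigma$ of Brion and Vergne \cite{BV}. If $\Sigma$ is unimodular, then
$$\Td^h_\Sigma=e^{-\sum_v\lceil h(v)\rceil x_v}\prod_vT(x_v),\qquad T(x)=\frac{x}{1-e^{-x}}.$$

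The functions $\Td^h_\nu/x_\nu$ and $1/x_\nu=\int_{\nu^\vee}e^{-m}dm$ are additive when $\nu$ is subdivided into cones of the same dimension. Indeed, duality of cones is a valuation, and exponential sums and integrals are valuations which vanish on polyhedra containing a line \cite{Bar}.

An \emph{edge subdivision} is a star subdivision at a rational ray in the relative interior of a $2$-dimensional cone. The proof of the next lemma uses Brion's pushforward of piecewise polynomials \cite{Brion}.

\begin{lemma}\label{lem:edge}
Let $\Sigma'$ be a simplicial subdivision of $\Sigma$. There is a sequence of edge subdivisions $\Sigma=\Sigma_0,\dots,\Sigma_k$, with new rays $\epsilon_1,\dots,\epsilon_k$, such that $\Sigma_k$ subdivides $\Sigma'$ and
$$\Td^h_{\Sigma'}-\Td^h_\Sigma=\sum_ix_{\epsilon_i}F_i\qquad\text{with }F_i\in R(\Sigma_{i-1}).$$
\end{lemma}

\begin{proof}
Choose rational linear forms whose sign conditions cut out the cones of $\Sigma'$. For each form in turn, subdivide every $2$-cone on which it changes sign, at the ray where it vanishes. This creates no new such $2$-cones, and the process ends with a subdivision $\Sigma_k$ of $\Sigma'$.

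If $\epsilon_i$ lies in the cone $\{v_1,v_2\}$, then $x_{\epsilon_i}=\min(\xi_1,\xi_2)$, where $\xi_j$ is a positive multiple of $x_{v_j}\in R(\Sigma_{i-1})$. Since $(x_{\epsilon_i}-\xi_1)(x_{\epsilon_i}-\xi_2)=0$, we have $R(\Sigma_i)=R(\Sigma_{i-1})+x_{\epsilon_i}R(\Sigma_{i-1})$. Hence $\Td^h_{\Sigma'}=F+\sum x_{\epsilon_i}F_i$ for some $F\in R(\Sigma)$.

For $\nu\in\Sigma$ and $G\in R(\Sigma_k)$, put $I_\nu(G)=\sum G_{\nu'}/x_{\nu'}$, summing over the cones $\nu'\subset\nu$ of the same dimension as $\nu$. By additivity, $I_\nu(G)$ can be computed on any intermediate simplicial fan on which $G$ is defined. So $I_\nu(F)=F_\nu/x_\nu$ and $I_\nu(\Td^h_{\Sigma'})=\Td^h_\nu/x_\nu$. Compute $I_\nu(x_{\epsilon_i}F_i)$ on $\Sigma_i$. Only the subdivided cones contribute, and the two halves of each contribute a multiple of
$$\frac{\xi_1}{\xi_1(\xi_2-\xi_1)}+\frac{\xi_2}{\xi_2(\xi_1-\xi_2)}=0 .$$
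Therefore $F=\Td^h_\Sigma$.
\end{proof}

\subsection{Local Euler characteristics}
Let $Z$ be a fan cycle in $\R^N$ and $h$ a piecewise linear function on its support, with rational slopes. Choose a simplicial fan $\Lambda$ carrying $Z$ and $h$, and let $\eta(Z,h)$ be the weight of the origin in $\Td^h_\Lambda\cdot Z$.

\begin{lemma}\label{lem:eta}
The number $\eta(Z,h)$ is independent of $\Lambda$, and is unchanged when an integer linear form is added to $h$. Suppose that $Z$ is invariant under a rational subspace $L$, and that $h(x+l)=h(x)+h(l)$ for $l\in L$. Then
\begin{enumerate}
\item if $h$ vanishes on $L$, then $\eta(Z,h)=\eta(Z/L,h)$;
\item if $h$ takes a non-integer value on $L\cap\Z^N$, then $\eta(Z,h)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In Lemma \ref{lem:edge}, the function $x_{\epsilon_i}$ vanishes on all rays of $\Sigma_{i-1}$. So the origin has weight $0$ in $x_{\epsilon_i}\cdot(F_i\cdot Z)$, which proves independence. Adding $m$ to $h$ multiplies $\Td^h$ by $e^{-m}$, which acts as the identity. For the rest, split the lattice and use a product fan, so that $\eta$ is a product. Each factor $\R$ of $L$ on which $h$ has slope $a$ contributes $1-\lceil a\rceil-\lceil-a\rceil$. This is $1$ if $a\in\Z$ and $0$ otherwise.
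\end{proof}

For a cycle $Z$ on a stratum, let $Z_x$ be its tangent fan at a point $x$, and put
$$\eta_Z(x)=\eta(Z_x,0).$$
This function is constant on the open cells of any complex carrying $Z$. Conversely, if $\eta_Z$ is constant on the open cells of a complex, then that complex carries $Z$. Indeed, by Lemma \ref{lem:eta}(1) the weights of the top dimensional component of $Z$ are the values of $\eta_Z$ at its general points. Subtract this component and use induction. The same argument shows that the germ of $\eta_Z$ at a point determines the germ of $Z$. In particular \emph{the two germs are invariant under the same translations}.

We call $Z$ \emph{$K$-integral} if $\eta_Z$ takes integer values. To explain the name, let $\Lambda$ be a complete projective unimodular fan, with toric variety $X_\Lambda$. By \cite{FS}, the cycles carried by $\Lambda$ form the rational Chow ring of $X_\Lambda$, on which $x_v$ acts as the toric divisor $D_v$. So each of them is $\ch(E)$ for a unique $E\in K(X_\Lambda)\otimes\Q$.

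\begin{lemma}\label{lem:integral}
Let $Z=\ch(E)$ be as above. On the relative interior of a cone $\lambda$ we have $\eta_Z=\chi(V(\lambda),E)$, and $Z$ is $K$-integral if and only if $E\in K(X_\Lambda)$. In this case
\begin{enumerate}
\item $\eta(Z,h)$ is an integer for every $h$;
\item $e^g\cdot Z$ is $K$-integral for every piecewise linear $g$ with integer slopes;
\item the stable intersection of $Z$ with a rational subspace is $K$-integral.
\end{enumerate}
\end{lemma}

\begin{proof}
The star of $Z$ at $\lambda$ is $\ch(E|_{V(\lambda)})$, so the formula is the Hirzebruch--Riemann--Roch theorem on $V(\lambda)$. The sheaves $\cO_{V(\lambda)}$ generate $K(X_\Lambda)$. Moreover the pairing $\chi(E\otimes E')$ is perfect over $\Z$, because its associated graded is the intersection pairing. This gives the criterion.

For the rest we may subdivide $\Lambda$ and pull back $E$. Then $\eta(Z,h)=\chi(E(-\sum\lceil h(v)\rceil D_v))$, and $e^g\cdot Z$ is the Chern character of a twist of $E$. By \cite{FS}, the stable intersection in (3) is the Chern character of the pullback of $E$ to a toric compactification of the corresponding subtorus.
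\end{proof}

\begin{definition}
A function on a stratum is \emph{balanced} if it equals $\eta_Z$ for a $K$-integral cycle $Z$. This cycle is unique, and is called the \emph{Chern character} of the function. A function $\varphi$ on $X$ is balanced if all the $\varphi_S$ in \eqref{eq:strata} are. These functions form the group $\Bal(X)$.
\end{definition}

By Lemma \ref{lem:integral} and the remarks before it, a constructible function on a stratum is balanced exactly when it is locally a Grothendieck weight in the sense of \cite{Shah}.

\begin{example}
If $Z$ is a $1$-cycle, then $\eta_Z$ is the weight on each edge, and is half the sum of the adjacent weights at each vertex. Hence the function $1$ on a tropical curve $C$ without boundary is balanced, with Chern character $C-\frac12K_C$.
\end{example}

\section{Todd classes}\label{sec:todd}

\subsection{Models}
Since edge lengths may be incommensurable, a stratum need not have a triangulation with rational slopes. We get around this by letting the lengths vary.

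Fix an embedding $H$ and a cell structure $\cP$ of a stratum $S$. Let $\Gamma\subset\R$ be a non-zero finitely generated group containing the coordinates of all vertices. Let $B=\Hom(\Gamma,\R)$, with the lattice $\Hom(\Gamma,\Z)$, and let $\beta_0\in B$ be the inclusion. Notice that $\beta_0$ lies on no rational hyperplane.

For $\beta\in B$ and a cell $P$, define $P_\beta$ by applying $\beta$ to the coordinates of the vertices and keeping the recession cone. The face posets, tangent cones and incidences of the cells are expressed by finitely many integer linear equations and strict inequalities between elements of $\Gamma$. They are therefore preserved for $\beta$ in a small open rational polyhedral cone $U\ni\beta_0$, whose closure we take to be pointed. Put
$$\wt P=\{(x,\beta)\mid \beta\in U,\ x\in P_\beta\},\qquad\wt S=\bigcup_P\wt P\subset\R^M\times B .$$
The closure of $\wt P$ is a pointed rational polyhedral cone.

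Let $a$ be a vertex of $P$. The map $(x,\beta)\mapsto(x-\beta(a),\beta)$ identifies $\wt S$, near the relative interior of $\wt P$, with an open subset of the product of $B$ and the tangent cone of $S$ along $P$. We give the tangent cone the integer affine structure of $S$, and call these maps \emph{product charts}. They differ by integer linear maps. A cycle $Z$ carried by $\cP$ spreads out to a cycle $\wt Z$ on $\wt S$ with the same weights, and so does a function which is constant on open cells. In a product chart $\wt Z$ is $Z\times B$, so $\eta_{\wt Z}$ is the spread of $\eta_Z$.

\begin{definition}
A \emph{model} of $S$ is a choice of $H,\cP,\Gamma,U$, together with a rational simplicial fan $\Sigma$ supported on the closure of $\wt S$, such that the closure of each $\wt P$ is a union of cones. A cone of $\Sigma$ is \emph{over $U$} if its relative interior lies in $\wt S$, and \emph{horizontal} if it projects to $0\in B$.
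\end{definition}

A cycle $C$ on $\wt S$ is carried by $\Sigma$ if it is given by weights on the cones over $U$. Formula \eqref{eq:weight} is local, so $R(\Sigma)$ acts on these cycles. Such a cycle meets $S=\{\beta=\beta_0\}$ transversally, and we write $C|_S$ for the stable intersection. This operation commutes with corner loci and with pushforwards over $B$, and $\wt Z|_S=Z$. A model is \emph{adapted} to a cycle $Z$ on $S$ if $Z=C|_S$ for some $C$ carried by $\Sigma$. In this case, restricting the functions $x_v$ to $S$, we have $\Td_\Sigma\cdot Z=(\Td_\Sigma\cdot C)|_S$.

\begin{lemma}\label{lem:simplicial}
Let $\Sigma$ and $\Delta$ be rational fans and let $\pi$ be an integer linear map sending $|\Sigma|$ into $|\Delta|$. After subdividing both fans, we may assume that $\Delta$ is unimodular, that $\Sigma$ is simplicial, and that $\pi$ maps cones onto cones.
\end{lemma}

\begin{proof}
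Make $\Delta$ unimodular and so fine that each $\pi(\sigma)$ is a union of cones. The cone $\sigma\cap\pi^{-1}(\delta)$ maps onto a convex union of faces of $\delta$, which is a face. Triangulate the fan formed by these cones without adding rays.
\end{proof}

\subsection{The Todd class of a balanced function}

\begin{proposition}\label{prop:indep}
For a cycle $Z$ on $S$, the class of $\Td_\Sigma\cdot Z$ in $\CH_*(X)$ is the same for all adapted models.
\end{proposition}

\begin{proof}
\emph{Subdividing $\Sigma$.} By Lemma \ref{lem:edge} we must show that $x_\epsilon\cdot C|_S\sim0$, where $\epsilon$ is the new ray of an edge subdivision in a cone $\{v_1,v_2\}$, and $C$ is carried by the fan before this subdivision. Apply \eqref{eq:graph}, using the polyhedra cut out by the subdivided fan. Their extremal recession rays are horizontal rays, so $x_\epsilon(\rho)\neq0$ only if $\rho=\epsilon$ is horizontal. Then $v_1$ and $v_2$ are horizontal too. So $\epsilon$ is a non-extremal recession ray of the polyhedra before the subdivision, and it contributes zero.

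\emph{Changing $\cP$, $\Gamma$ and $U$.} Let $\Sigma^0$ be the fan of horizontal cones. Along a half-line of direction $\rho$ in $S$, the eventual slope of $x_v$ is $x_v(\rho,0)$. Thus $x_v$ is bounded on $S$ unless $v$ is horizontal, and in that case $\Sigma^0$ determines it up to a bounded function. By \eqref{eq:graph}, a product with a bounded factor is equivalent to zero. Hence the class of $\Td_\Sigma\cdot Z$ depends only on $H$ and $\Sigma^0$.

Suppose we are given two adapted models with the same $H$. They cut out two cell structures on $S$, both carrying $Z$. Let $\Gamma'$ contain both groups, as well as the coordinates of the vertices of a common refinement. Choose a small cone $U'$ for $\Gamma'$. Pull both fans back to $\R^M\times\overline{U'}$ and triangulate them without adding rays. This does not change their horizontal cones. The two new models have the same support and both carry $\wt Z$, so we can compare them with a common subdivision.

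\emph{Changing $H$.} It is enough to compare an embedding $H_1$ with one of the form $(H_1,H_2)$. Using a common cell structure, the linear projection identifies the two spaces $\wt S$. By Lemma \ref{lem:simplicial} there are adapted models for which it maps cones onto cones. It then identifies the cones over $U$, with their lattices. The two cycles $\Td\cdot\wt Z$ are computed from these cones alone, so they are equal.
\end{proof}

\begin{definition}
Let $\varphi$ be a balanced function on a stratum $S$, with Chern character $Z$. Set $\tau_X(\overline\varphi)=\Td_\Sigma\cdot Z\in\CH_*(X)$, for any adapted model $\Sigma$. Extend $\tau_X$ to $\Bal(X)$ by \eqref{eq:strata}.
\end{definition}

Any two cycles have a common adapted model, so $\tau_X$ is additive. Its image spans $\CH_*(X)$, because $\Td_\Sigma$ is invertible and every cycle has a non-zero multiple which is $K$-integral. In the cylindrical case no model is needed.

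\begin{lemma}\label{lem:cyl}
If $Z$ is a cylindrical $K$-integral cycle on $S$, then $\tau_X(\overline{\eta_Z})=\prod_{D\not\supset S}T(h_D)\cdot Z$, for any functions $h_D$ of type $D$.
\end{lemma}

\begin{proof}
Use the embedding of Lemma \ref{lem:embed}. For large $c$, both $S$ and $Z$ are invariant under translation of the coordinate $h_D$ in the region $h_D\geq c$. Subdivide the compact set where all $h_D\leq c$ into small cells, and attach the orthant $\R_{\geq0}^I$ to each cell on which $h_D=c$ for all $D\in I$. For small $U$, the closures of the spread cells and their faces form a fan. Triangulating it without new rays gives an adapted model whose horizontal cones are coordinate orthants. The function $x_v$ of the ray in the direction $D$ differs from $h_D$ by a bounded function, and the other $x_v$ are bounded. Two functions of type $D$ also have bounded difference.
\end{proof}

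\section{The Riemann--Roch theorem}\label{sec:grr}

\begin{definition}\label{def:branch}
Let $f:X\to Y$ be a morphism and let $\varphi\in\Bal(X)$. Let $x$ be a point of a stratum $S$ near which $\varphi_S$ is not identically zero, and let $L_x$ be the largest subspace under whose translations the germ of $\varphi_S$ at $x$ is invariant. We call $x$ a \emph{ramification point} if the differential $df$ does not map the integer vectors of $L_x$ onto the integer vectors of $df(L_x)$. The \emph{branch locus} is the closure of the image of the ramification points.
\end{definition}

\begin{example}
Constant maps and inclusions of subspaces are unramified along every function. A morphism of manifolds which in sedentarity $0$ is locally a coordinate projection of Bergman fans is unramified along $\one_X$. Indeed, the lattice of $L_x$ is generated by the indicator vectors of the connected components of a matroid. This covers degree $1$ modifications and projections from products.
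\end{example}

We prepare the proof of Theorem \ref{thm:grr} with two lemmas. Let $C$ be a cycle carried by a model $\Sigma$. On the ideal of $R(\Sigma)$ generated by the $x_\sigma$ with $\sigma$ over $U$, define a linear form by
$$\langle C,x_\sigma F\rangle=(F\cdot C)(\sigma).$$
This is well defined: by \eqref{eq:weight}, its value on a monomial can always be computed with $\sigma$ equal to the support of that monomial. Clearly $\langle F\cdot C,G\rangle=\langle C,FG\rangle$.

For $\sigma$ over $U$ and $h$ linear on cones with rational slopes, define $G_{\sigma,h}$ on the cones $\nu\supset\sigma$ by
$$G_{\sigma,h}=x_\nu\sum e^{-m},\quad\text{summed over the }m\in M_\nu\text{ with }m\geq h\text{ on }\nu\text{ and }m=h\text{ on }\sigma,$$
and let it be zero on the other cones. In the expression $\eta(C_x,h)$, the function $h$ stands for its directional derivative at $x$.

\begin{lemma}\label{lem:G}
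We have $G_{\sigma,h}\in x_\sigma R(\Sigma)$, and $\langle C,G_{\sigma,h}\rangle=\eta(C_x,h)$ for $x$ in the relative interior of $\sigma$.
\end{lemma}

\begin{proof}
If $h$ is not integral on $N_\sigma$, then $G_{\sigma,h}=0$, and $\eta(C_x,h)=0$ by Lemma \ref{lem:eta}(2). Otherwise choose an integer linear function $m_0$ on a product chart at $x$ which agrees with $h$ on $\sigma$, and extend it linearly over the cones containing $\sigma$. Let $\Sigma/\sigma$ be the quotient of the star of $\sigma$, taken in this chart. Since $x_\nu=x_\sigma x_{\nu/\sigma}$, we have
$$G_{\sigma,h}=x_\sigma\,e^{-m_0}\Td^{h-m_0}_{\Sigma/\sigma}.$$
The factor $e^{-m_0}$ acts as the identity near $x$. Therefore $\langle C,G_{\sigma,h}\rangle=\eta(C_x/\spn\sigma,h-m_0)$, which equals $\eta(C_x,h)$ by Lemma \ref{lem:eta}.
\end{proof}

Next let $\pi:\Sigma\to\Delta$ be a map of models over $U$ as in the conclusion of Lemma \ref{lem:simplicial}, and let $\delta\in\Delta$ be over $U$. For $s\in(\Q\cap[0,1))^\delta$ put
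$$g_s=\sum_{w\in\delta}s_w\,\pi^*x_w,\qquad\text{and let}\qquad\cO_\delta=\prod_{w\in\delta}(1-e^{-x_w}).$$
Let $\Sigma(\delta)$ be the set of cones which map onto $\delta$ and have no ray contracted by $\pi$.

\begin{lemma}\label{lem:sectors}
The following sum has finitely many non-zero terms, and
$$\Td_\Sigma\,\pi^*\cO_\delta=\sum_s\ \sum_{\sigma\in\Sigma(\delta)}(-1)^{\dim\sigma-\dim\delta}\,G_{\sigma,g_s}.$$
\end{lemma}

\begin{proof}
We check this on a cone $\nu$. For $w\in\delta$, let $\nu_w$ be the set of rays $v\in\nu$ with $\pi(v)=a_vw$ for some $a_v>0$. These sets are disjoint, and $\pi^*x_w=\sum_{v\in\nu_w}a_vx_v$ lies in $M_\nu$. If some $\nu_w$ is empty, both sides vanish. Otherwise, for $m\in M_\nu$ with $m\geq0$, put $s_w(m)=\min_{v\in\nu_w}m(v)/a_v$.

Each such $m$ is uniquely of the form $m'+\sum k_w\pi^*x_w$, where the $k_w$ are non-negative integers, $m'\geq0$, and $s_w(m')<1$ for all $w$. So the left hand side is $x_\nu\sum e^{-m'}$. Group its terms by the value $s$ of $(s_w(m'))_w$, for which there are finitely many possibilities. This value is $s$ exactly when $m'\geq g_s$, with equality on at least one ray of each $\nu_w$. Inclusion-exclusion over the non-empty subsets of each $\nu_w$ gives the right hand side.
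\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:grr}]
By \eqref{eq:strata} we may treat one stratum $S$ at a time. So let $\varphi$ be a balanced function on $S$ with Chern character $Z$, and suppose $f(S)\subset S'$.

Choose embeddings $H$ of $S$ and $H'$ of $S'$, and replace $H$ by $(H,H'\circ f)$. Then $f$ is the restriction of a linear projection. Choose cell structures such that $Z$ is carried by the first and $f$ maps cells onto cells, and spread them out using the same $\Gamma$ and $U$. The projection gives a map $\pi:\wt S\to\wt S'$, which is $df\times\mathrm{id}$ in product charts. Choose models $\Sigma$ and $\Delta$ as in Lemma \ref{lem:simplicial}. Define a cycle carried by $\Delta$, and its slice, by
$$C=\Td_\Delta^{-1}\cdot\,\pi_*(\Td_\Sigma\cdot\wt Z),\qquad W=C|_{S'} .$$
Then $\Delta$ is adapted to $W$, and
\begin{equation}\label{eq:cycle}
\Td_\Delta\cdot W=f_*(\Td_\Sigma\cdot Z).
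\end{equation}
We will show that $\eta_W$ is integer valued, and that it equals $f^\circ_*\varphi$ outside of the branch locus. The theorem then follows from \eqref{eq:cycle} and Lemma \ref{lem:push}, with $f_!\overline\varphi=\overline{\eta_W}$.

\emph{A formula for $\eta_C$.} Let $y\in\wt S'$ lie in the relative interior of $\delta$. Since $\Delta$ is unimodular, $G_{\delta,0}=\Td_\Delta\cO_\delta$. Also $\pi^*x_\delta=\sum[N_\delta:\pi N_\sigma]\,x_\sigma$, summed over the cones $\sigma$ which map bijectively to $\delta$. Together with the projection formula, this shows that $\pi_*$ and $\pi^*$ are adjoint for our pairing. So by Lemma \ref{lem:G},
$$\eta_C(y)=\langle\Td_\Delta\cdot C,\cO_\delta\rangle=\langle\wt Z,\Td_\Sigma\,\pi^*\cO_\delta\rangle .$$
The relative interiors of the cones $\sigma$ mapping onto $\delta$ cut the fibre $\pi^{-1}(y)$ into relatively open polyhedra of dimension $\dim\sigma-\dim\delta$. The bounded ones are those with $\sigma\in\Sigma(\delta)$. Therefore Lemmas \ref{lem:sectors} and \ref{lem:G} give
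\begin{equation}\label{eq:sectors}
\eta_C(y)=\sum_s\int_{\pi^{-1}(y)}\eta(\wt Z_x,g_s)\,d\chi_b(x).
\end{equation}

\emph{Integrality.} The cycle $\wt Z$ is $K$-integral, so every integrand in \eqref{eq:sectors} is integer valued by Lemma \ref{lem:integral}(1). Hence $C$ is $K$-integral. By Lemma \ref{lem:integral}(3), so is $W$.

\emph{Outside of the branch locus.} The ramification points form a union of open cells. So the complement $O\subset S'$ of the closure of their image is an open union of open cells. Let $y$ lie in its spread $\wt O$, and let $x\in\pi^{-1}(y)$ be in the support of $\wt Z$. In a product chart, $\wt Z_x$ is invariant under $L=L_x\times B$, and $\pi$ maps the lattice of $L$ onto the lattice of $\pi(L)$. The space $L$ contains the span of the smallest cone of $\Sigma$ containing $x$, so $\pi(L)\supset\spn\delta$. Therefore the lattice of
$$L'=L\cap\pi^{-1}(\spn\delta)$$
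is mapped onto $N_\delta$.

Near $y$, translation along $\spn\delta$ changes $\sum s_wx_w$ by a linear function. Thus $g_s$ satisfies the hypothesis of Lemma \ref{lem:eta} for the subspace $L'$, and it takes each of the values $s_w$ on the lattice of $L'$. By part (2) of that lemma, $\eta(\wt Z_x,g_s)=0$ unless $s=0$.

Only the term $s=0$ remains in \eqref{eq:sectors}, and it says that on $\wt O$ the function $\eta_C$ is the spread of $f^\circ_*\varphi$. In particular $\eta_C$ is invariant under $B$ in the product charts of $\wt O$, and then so is $C$. Hence $C=W\times B$ in these charts, and $\eta_W=\eta_C=f^\circ_*\varphi$ on $O$ by Lemma \ref{lem:eta}(1). This completes the proof.
\end{proof}

\begin{example}\label{ex:ram}
Let $X$ be the tropical curve with two trivalent vertices, one edge of length $1$ and four infinite leaves. Let $f:X\to\TP^1$ map the edge onto $[0,2]$, and have slope $1$ on the leaves. The function $f_*\one_X$ is $1$ on the branch locus $[0,2]$ and $2$ elsewhere, so it is not balanced. One may take $f_!\one_X=2-\one_{\{0\}}+\one_{\{1\}}-\one_{\{2\}}$.

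A rule for $f_!$ which is local on the target and invariant under isomorphisms would have to give $2+a(\one_{\{0\}}+\one_{\{2\}})$ for some $a$. Taking degrees forces $2+2a=\chi(X)=1$, so $a$ cannot be an integer. Thus Theorem \ref{thm:grr} cannot be strengthened in either of these two ways.
\end{example}

\begin{rem}
Suppose $X$ has no boundary. Then $\tau_X$ is the class of the Chern character, by Lemma \ref{lem:cyl}. A balanced function $\Phi$ on $X\times\R$ is independent of $t$ for $t\gg0$ and for $t\ll0$, and the difference of these two fibres has Chern character $\partial\ch(\Phi)$. So $\tau_X$ identifies $\CH_*(X)$ with the quotient of $\Bal(X)\otimes\Q$ by such differences, in analogy with the isomorphism of \cite{BFM}. We do not give a similar presentation of the kernel of $\tau_X$ for spaces with boundary.
\end{rem}

\section{Noether's formula and Chern numbers}\label{sec:noether}

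\subsection{The Todd class of a manifold}
Let $X$ be a tropical manifold. For a set $I$ of boundary divisors, let $X_I$ be the set of points lying on exactly these divisors, and write $X^o=X_\emptyset$. Each $X_I$ has a total Chern cycle $c(X_I)$, given in charts by the Chern--Schwartz--MacPherson cycles of matroids, and $c(X)=\sum_Ic(X_I)$ \cite[Section 3]{LRS}. For a surface this is $1-K_X+c_2(X)$, as in \cite{Shaw}. Cycles on $X_I$ can be multiplied \cite{ShawInt,FR}, and the product is local and compatible with corner loci.

Near $X_I$, a cylindrical cycle $C$ on $X^o$ is the product of $\R^I$ with a cycle $C_I$ on $X_I$. For example, $c(X^o)_I=c(X_I)$. Formula \eqref{eq:graph}, applied to polyhedra whose recession cones are orthants, gives $h_D\cdot C\sim C_{\{D\}}$. Since $h_D\cdot C$ is again cylindrical, induction gives
\begin{equation}\label{eq:boundary}
\Big(\prod_{D\in I}h_D\Big)\cdot C\sim C_I .
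\end{equation}
Thus $c(X)\sim\prod_D(1+h_D)\cdot c(X^o)$. As in \cite{Shaw,LRS}, boundary divisors are moved into the interior before they are intersected. So polynomials in the Chern cycles of $X$ are computed from this representative, in the ring of cycles on $X^o$. Their classes do not depend on the choice of the $h_D$.

The next lemma is a local statement about matroids. It is a consequence of the work of Berget, Eur, Spink and Tseng \cite{BEST}, and is close to results in \cite{LLPP,Cheng,Wang}.

\begin{lemma}\label{lem:matroid}
Let $S$ be a stratum of a tropical manifold, with formal Chern roots $\alpha_i$.
\begin{enumerate}
\item If $\theta$ is a symmetric integer polynomial in the $e^{\alpha_i}-1$, then $\theta\td(S)$ is $K$-integral.
\item The function $\rk\F^p$ on $S$ is balanced, with Chern character $\ch(\Omega^p_S)\td(S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Tangent fans of Bergman fans are Bergman fans, so we may work at the origin of the fan of a matroid of rank $d+1$. We use the following facts about its tautological $K$-classes $\cS$ and $\cQ$ on the permutohedral variety \cite[Theorem C and Sections 5, 7, 8]{BEST}.
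\begin{itemize}
\item The class $\cS$ has rank $d+1$ and $\cS+\cQ$ is trivial. The Bergman fan is $c_{\rm top}(\cQ)$, which vanishes if there are loops, and its $i$-th Chern cycle is $c_i(\cS)c_{\rm top}(\cQ)$.
\item If the matroid is loopless and realizable over $\mathbb C$, then $\lambda_{-1}\cQ^\vee$ is the structure sheaf of the wonderful compactification of the arrangement complement. On it, $\cS-1$ restricts to the logarithmic tangent bundle.
\item Fix the rank and the ground set. The degree of a given polynomial in the Chern classes of $\cS$ and $\cQ$, with coefficients in the Chow ring, is a valuative function of the matroid. A valuative function is determined by its values on matroids realizable over $\mathbb C$.
\end{itemize}
We have $\ch(\lambda_{-1}\cQ^\vee)=c_{\rm top}(\cQ)\td(\cQ)^{-1}=c_{\rm top}(\cQ)\td(\cS)$, which is the Todd cycle of the Bergman fan. The polynomial $\theta$ is the Chern character of an integer polynomial in the exterior powers of $\cS$. So (1) follows from Lemma \ref{lem:integral}.

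For (2) we must compute $\chi\big(\lambda^p(\cS^\vee-1)\cdot\lambda_{-1}\cQ^\vee\big)$, which is valuative and vanishes if there are loops. In the realizable case it is the Euler characteristic of the sheaf of logarithmic $p$-forms. The $k$-th cohomology of an arrangement complement has Hodge type $(k,k)$, so by \cite{Del} this is the $p$-th Betti number of the complement. That is the $p$-th unsigned coefficient of the reduced characteristic polynomial, which is also valuative. Hence the two numbers agree for all matroids. By \cite{Zha}, this coefficient is the rank of $\F^p$ at the origin.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:todd}]
Let $y$ be a variable. On $X_I$ put $r^I=\sum_py^p\rk\F^p$ and $Z^I=\sum_py^p\ch(\Omega^p_{X_I})\td(X_I)$. By Lemma \ref{lem:matroid}, $r^I$ has Chern character $Z^I$. At a point of $X_J$, the value of $\overline{r^I}$ is $(1+y)^{|J\setminus I|}r^J$ if $I\subset J$, and zero otherwise. So on $X$ we have
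$$\sum_py^p\rk\F^p=\sum_I(-y)^{|I|}\,\overline{r^I},$$
and the functions $\rk\F^p$ are balanced. Moreover $(Z^\emptyset)_I=(1+y)^{|I|}Z^I$. By Lemma \ref{lem:cyl} and \eqref{eq:boundary}, applying $\tau_X$ gives
\begin{align*}
\sum_I(-y)^{|I|}\prod_{D\notin I}T(h_D)\cdot Z^I
&=\prod_D\Big(T(h_D)-\frac{y\,h_D}{1+y}\Big)\cdot Z^\emptyset\\
&=\prod_D\frac{(1+ye^{-h_D})\,T(h_D)}{1+y}\cdot Z^\emptyset .
\end{align*}
Since $c(X)=\prod_D(1+h_D)\cdot c(X^o)$, the last expression is $\sum_py^p\ch(\Omega^p_X)\td(X)$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:sheaf} and \ref{cor:rel}]
By proper base change, $\sum_q(-1)^q\rk R^qf_*\F^p=f_*\rk\F^p$. So Corollary \ref{cor:sheaf} follows from Theorems \ref{thm:grr} and \ref{thm:todd}.

In Corollary \ref{cor:rel}, the function $y\mapsto\chi(f^{-1}(y))$ is balanced by Theorem \ref{thm:grr}. The $1$-dimensional part of its Chern character is a multiple $\chi_0[Y]$, because $Y$ is a connected manifold. So this function differs from $\chi_0\one_Y$ at finitely many points. Now use $\tau_Y(\one_Y)=Y-\frac12K_Y$ and $\tau_Y(\one_{\{y\}})=y$, and take the $0$-dimensional part of Corollary \ref{cor:sheaf} for $p=0$.
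\end{proof}

\subsection{Chern numbers}
We recall two theorems on the complex cobordism ring $MU_*$, see \cite[Chapter VII]{Stong}.

The first is due to Hattori and Stong. A collection of rational numbers, indexed by the Chern monomials of degree $n$, comes from $MU_{2n}$ if and only if it gives an integer value to $\theta\td$ for every symmetric integer polynomial $\theta$ in the $e^{\alpha_i}-1$. Here the $\alpha_i$ are the Chern roots.

The second is due to Milnor and Novikov. The ring $MU_*$ is generated by the projective spaces and the hypersurfaces of bidegree $(1,1)$ in products of two projective spaces. Moreover, a class in $MU_{2n}$ is a sum of products of classes of smaller positive dimensions if and only if the number $s_n=\sum\alpha_i^n$ vanishes on it.

\begin{proof}[Proof of Theorem \ref{thm:cob}]
The Chern roots of a tropical manifold $X$ are those of $X^o$ together with the $h_D$. Hence
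$$\theta\td(X)=\prod_DT(h_D)\cdot Z,\qquad Z=\sum_jF_j\cdot\theta_j\td(X^o),$$
where the $F_j$ are integer polynomials in the $e^{h_D}$ and the $\theta_j$ are as in Lemma \ref{lem:matroid}(1). The cycle $Z$ is cylindrical, and it is $K$-integral by Lemmas \ref{lem:matroid}(1) and \ref{lem:integral}(2). By Lemma \ref{lem:cyl} and Theorem \ref{thm:grr} for the map to a point,
$$\deg\big(\theta\td(X)\big)=\int_X\overline{\eta_Z}\,d\chi\in\Z .$$
So $X$ has the Chern numbers of a class in $MU_{2n}$.

Conversely, call a cobordism class \emph{tropical} if it arises in this way. Sums of tropical classes are tropical. So are products, by the product formula for Chern cycles \cite[Section 5]{LRS}. The class of $\mathbb CP^n$ is tropical, since it is given by $\TP^n$.

Now let $g$ be a tropical polynomial which induces a unimodular triangulation of a dilated standard simplex, or of a product of two standard simplices, of dimension $n+1$. The closure $X$ of its hypersurface in the corresponding tropical toric variety is a tropical manifold \cite[Section 2.3]{LRS}. The local matroids of $X^o$ have corank one, so in the notation of Lemma \ref{lem:matroid} the class $\cQ$ has rank one and $c_1(\cQ)=g$. Therefore $c(X^o)=(1+g)^{-1}g\cdot\R^{n+1}$. The factor $\prod_D(1+h_D)$ is given by the functions $x_v$ of the ambient fan, and $g$ differs from the support function of the polytope by a bounded function. So the Chern numbers of $X$ are the same toric intersection numbers that give those of a smooth complex hypersurface with this Newton polytope. Thus the hypersurfaces of bidegree $(1,1)$, and the hypersurfaces of any degree $d$ in $\mathbb CP^{n+1}$, have tropical classes.

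We finish with Milnor's argument for algebraic varieties. The values of $s_n$ on tropical classes are closed under addition. They include $s_n(\mathbb CP^n)=n+1>0$, and also $d(n+2-d^n)$, which is negative for $d\geq4$. So they form a subgroup of $\Z$. It contains the values on the generators above, so it is all of $s_n(MU_{2n})$. Every class in $MU_{2n}$ is therefore the sum of a tropical class and of products of classes of smaller positive dimensions. By induction on $n$, it is tropical.
\end{proof}

\end{document}
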